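# Depth does not bound Stanley depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge1$ we construct a Cohen–Macaulay monomial quotient $S/I$ of dimension $d$ and Stanley depth $1$. We also construct a monomial ideal of depth $d+1$ and Stanley depth $2$ whose quotient ring has Stanley depth $d$. The values $1$ and $2$ are the smallest possible. This disproves Stanley's conjecture for ideals, Herzog's conjecture $\operatorname{sdepth} I\ge \operatorname{sdepth} S/I$, and Katthän's conjectures on the size of the gap and on Betti posets. For squarefree ideals and quotients of depth at least $d$, we show that the least possible Stanley depth has order $\sqrt d$.

## 1. Introduction

Fix an arbitrary field $K$. Let $S=K[x_1,\dots,x_n]$ and let $J\subsetneq I\subseteq S$ be monomial ideals. A *Stanley decomposition* of $I/J$ is a finite vector space decomposition $I/J=\bigoplus_j u_jK[Z_j]$, where $u_j$ is a monomial, $Z_j$ is a set of variables, and $u_jK[Z_j]$ is free over $K[Z_j]$. The *Stanley depth* $\operatorname{sdepth} I/J$ is the largest value of $\min_j|Z_j|$ over all such decompositions. Put $\operatorname{spdim}=n-\operatorname{sdepth}$.

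Stanley [St] conjectured that $\operatorname{sdepth}\ge\operatorname{depth}$. The theory of lcm-lattices suggests a close relation between the two invariants. The lcm-lattice of a monomial ideal determines its minimal free resolution [GPW]. Mapes [Ma] described the ideals with a given lattice, and asked which properties lift from a lattice to the larger lattices with the same Betti numbers. Building on her description, Ichim, Katthän and Moyano-Fernández [IKM] proved that the lattice also determines $\operatorname{spdim}$, and that $\operatorname{spdim}$ has the same monotonicity as projective dimension.

Duval, Goeckner, Klivans and Martin [DGKM] disproved Stanley's conjecture with a Stanley–Reisner ring of depth $4$ and Stanley depth $3$. To our knowledge no larger gap has been established, and the following conjectures have remained open.

1. **Stanley's conjecture for ideals:** $\operatorname{sdepth}I\ge\operatorname{depth}I$. It holds for ideals with at most seven generators [Ka1].
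2. **Katthän's conjecture** ([Ka2]; see [DGKM, §3.2]): $\operatorname{sdepth}S/I\ge\operatorname{depth}S/I-1$.
3. **Herzog's conjecture** [He, Conjecture 64]: $\operatorname{sdepth}I\ge\operatorname{sdepth}S/I$. It holds for squarefree ideals in at most seven variables [KY].
4. **The Betti poset conjecture** [Ka2, Conjecture 2.4]: the poset of multidegrees carrying nonzero Betti numbers determines $\operatorname{spdim}S/I$ and $\operatorname{spdim}I$.

We show that all four fail by arbitrarily large amounts, and we determine what depth does imply about Stanley depth.

**Theorem A.** *For every $d\ge1$ there are monomial ideals $I\subset S$ and $I'\subset S'$, in suitable polynomial rings, such that $S/I$ and $S'/I'$ are Cohen–Macaulay of dimension $d$ and*

*(a) $\operatorname{sdepth}S/I=1$;*

*(b) $\operatorname{sdepth}I'=2$, while $\operatorname{depth}I'=d+1$ and $\operatorname{sdepth}S'/I'=d$.*

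This is best possible. Positive depth forces positive Stanley depth, and an ideal of depth at least $2$ has Stanley depth at least $2$ (Lemma 2.2). Adjoining a variable raises both invariants by one [HVZ, Lemma 3.6]. So every pair $(\operatorname{sdepth},\operatorname{depth})=(s,d)$ with $1\le s\le d$ occurs for quotients, and every pair with $2\le s\le d$ occurs for ideals.

In the squarefree case a weak form of Stanley's inequality survives, and we find its order of magnitude.

**Theorem B.** *If $J\subsetneq I$ are squarefree and $\operatorname{depth}I/J\ge d$, then $\operatorname{sdepth}I/J\ge\sqrt{2d}-3$. Conversely, there is an absolute constant $C$ such that for every $d\ge1$ there exist*

*(a) a Cohen–Macaulay Stanley–Reisner ring of dimension $d$ and Stanley depth at most $C\sqrt d$;*

*(b) a squarefree monomial ideal of depth at least $d$ and Stanley depth at most $C\sqrt d$.*

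The lower bound follows quickly from a theorem of Fløystad and Herzog [FH]. The main content is the matching construction.

**Corollary C.** *For every $c$ there are monomial ideals $I_1\subset S_1$ and $I_2\subset S_2$ with isomorphic Betti posets and $\operatorname{spdim}S_1/I_1\ge\operatorname{spdim}S_2/I_2+c$. The same holds with the ideals in place of the quotients.*

**Method.** Section 3 gives a configuration in $\mathbb N^7$ and a linear functional showing that it cannot be tiled, even fractionally, by lines and by cones of dimension at least two. The configuration is modelled on the relative complex of [DGKM, Remark 3.6].

In Section 4 we replace each coordinate by the total degree in a block of $t$ variables. This makes the depth at least $t$, and a count in high degrees shows that the obstruction persists. Counting of this kind also underlies Cimpoeaş's result [Ci] that high powers of the maximal ideal have Stanley depth one.

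Section 5 proves two general results that convert a module $I/J$ into a quotient ring and into an ideal. The first adapts the pigeonhole argument of [DGKM, Theorem 3.1]. Section 6 treats the squarefree case.

**A conflict with the literature.** Theorem A(a) with $d=2$ contradicts [Po, Theorem 3.3 and Corollary 3.4], which assert that Cohen–Macaulay modules $I/J$ of dimension $2$ have Stanley depth $2$. Section 7 gives a four-variable counterexample to that theorem, which can be checked by hand, and identifies a step of its proof that fails.

## 2. Preliminaries

Order $\mathbb N^n$ coordinatewise, where $0\in\mathbb N$. Write $|y|$ for the sum of the coordinates, $y\wedge g$ for the coordinatewise minimum, and $e_\sigma=\sum_{i\in\sigma}e_i$. Write $y^{i\to r}$ for $y$ with its $i$-th coordinate replaced by $r$.

A set $C\subseteq\mathbb N^n$ is *convex* if $u\le y\le v$ and $u,v\in C$ imply $y\in C$. The convex sets are exactly the sets of exponents of the monomials in $I\setminus J$. We write $K[C]$ for the corresponding module $I/J$, and $\operatorname{depth}C$ and $\operatorname{sdepth}C$ for its invariants. Both are $\infty$ if $C=\emptyset$. Down-sets correspond to quotient rings, and up-sets to ideals.

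A *cone* is a set $u+\mathbb N^Z$ with $Z\subseteq\{1,\dots,n\}$. It has *apex* $u$, *directions* $Z$ and *dimension* $|Z|$. A Stanley decomposition of $C$ is a finite partition into cones.

If $C'$ is closed upward in the convex set $C$, there is an exact sequence
$$0\to K[C']\to K[C]\to K[C\setminus C']\to0 .$$
If its terms have depths $a,b,c$ in this order, the depth lemma says
$$b\ge\min(a,c),\qquad a\ge\min(b,c+1),\qquad c\ge\min(b,a-1).$$

We also use the following standard facts. Depth is additive, and Stanley depth is superadditive, on products $C\times C'$. The Stanley depth of a finite disjoint union is at least the minimum over its parts. A nonempty up-set in $\mathbb N^n$, $n\geq 1$, has depth at least $1$.

Call $g\in\mathbb N^n$ a *bound* for $C$ if $y\in C\iff y\wedge g\in C$ for all $y$. Every sufficiently large $g$ is a bound for a given convex set. The next lemma is a form of the method of [HVZ].

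**Lemma 2.1.** *Let $g$ be a bound for the convex set $C$. Suppose that $C\cap[0,g]$ is covered by pairwise disjoint cones, each contained in $C$ and of dimension at least $k$. Then $\operatorname{sdepth}C\ge k$.*

*Proof.* Keep only the finitely many cones that meet $[0,g]$. For such a cone $T=u+\mathbb N^Z$, the set $\{y:y\wedge g\in T\}$ is the cone with apex $u$ and directions $Z\cup\{i:u_i=g_i\}$. These sets partition $C$. ∎

**Lemma 2.2** (cf. [Ci]). *If $\operatorname{depth}C\ge1$, then $\operatorname{sdepth}C\ge1$. If $U$ is an up-set with $\operatorname{depth}U\ge2$, then $\operatorname{sdepth}U\ge2$.*

*Proof.* The module $K[C]$ has no socle, so $C$ has no maximal element. By convexity, each $y\in C$ has an index $i$ with $y+\mathbb Ne_i\subseteq C$. Let $C_i$ be the set of $y$ for which $i$ is the least such index. Convexity gives $C_i+e_i\subseteq C_i$, so $C_i$ is a disjoint union of rays. Now apply Lemma 2.1.

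For the second statement, put $B=U\setminus(U+e_n)$. Then $K[B]=K[U]/x_nK[U]$ has positive depth, so $B$ has a decomposition into cones of positive dimension. None of them has direction $n$. Adding that direction to each cone gives a decomposition of $U$. ∎

To obtain Cohen–Macaulay examples we use the skeletons of [HSZ].

**Lemma 2.3.** *Let $D\subseteq\mathbb N^n$ be a nonempty down-set with $\operatorname{depth}D\ge d\ge1$ and with bound $(h,\dots,h)$, where $h\ge1$. Let $D^{[j]}$ be the set of $y\in D$ with $y_i\ge h$ for at most $j$ indices $i$.*

*(a) $K[D^{[d]}]$ is Cohen–Macaulay of dimension $d$, and $\operatorname{sdepth}D^{[d]}\le\operatorname{sdepth}D$.*

*(b) If $h$ is large enough, then $\operatorname{sdepth}D^{[d]}=\min(d,\operatorname{sdepth}D)$ and $\operatorname{sdepth}(\mathbb N^n\setminus D^{[d]})\le\operatorname{sdepth}(\mathbb N^n\setminus D)$.*

*Proof.* (a) The set $D^{[j]}\setminus D^{[j-1]}$ is a union of pairwise incomparable sets $B_Z\times[h,\infty)^Z$, with $|Z|=j$ and $B_Z$ finite. If it is nonempty, its depth and Stanley depth are therefore $j$. Descending from $D^{[n]}=D$, the depth lemma gives $\operatorname{depth}D^{[j]}\ge d$ for all $j\ge d$. The set $D^{[d]}$ contains no cone of dimension $d+1$, so its ring is Cohen–Macaulay of dimension $d$. Finally,
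$$\operatorname{sdepth}D\ge\min(\operatorname{sdepth}D^{[d]},d+1)=\operatorname{sdepth}D^{[d]}.$$

(b) Fix an optimal decomposition of $D$. Take $h$ so large that $g=(h-1,\dots,h-1)$ is a bound for $D$ and lies above every apex.

For a cone $u+\mathbb N^Z$ with $u\le g$, the set of its points with at most $r$ coordinates $\ge h$ decomposes into cones of dimension $\min(r,|Z|)$. This is clear if $r=0$ or $r\ge|Z|$. Otherwise choose $i\in Z$, split into the cases $y_i=u_i,\dots,h-1$ and $y_i\ge h$, and use induction on $|Z|$. Taking $r=d$ and using (a) proves the equality.

The up-sets $\mathbb N^n\setminus D^{[d]}$ and $\mathbb N^n\setminus D$ agree on $[0,g]$. In a decomposition of the first, every cone meeting $[0,g]$ has its apex there, and so lies in the second. Lemma 2.1 gives the inequality. ∎

## 3. A configuration in $\mathbb N^7$

For $b\in(\mathbb N\cup\{\infty\})^7$, the *box* $[b]$ is the set $\{y\in\mathbb N^7:y\le b\}$. Define
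$$\begin{aligned}
\Pi_1&=[\infty,\infty,1,0,1,0,0], &\qquad A_1&=[\infty,0,0,0,0,0,\infty],\\
\Pi_2&=[0,\infty,\infty,0,1,0,0], & A_2&=[0,0,0,0,0,\infty,\infty],\\
\Pi_3&=[0,1,\infty,\infty,1,0,0], & A_3&=[\infty,0,1,0,1,0,0],\\
\Pi_4&=[0,1,0,\infty,\infty,0,0], & A_4&=[0,1,0,1,0,\infty,0].\\
\Pi_5&=[0,1,0,1,\infty,\infty,0],
\end{aligned}$$
For $1\le k\le5$, let $\Gamma_k$ be the box of all vectors supported in $\{k,k+1,7\}$. Put
$$X=\bigcup_{k=1}^5(\Pi_k\cup\Gamma_k),\qquad A=A_1\cup A_2\cup A_3\cup A_4,\qquad Q=X\setminus A .$$
The boxes $A_1,A_2,A_3,A_4$ lie in $\Gamma_1,\Gamma_5,\Pi_1,\Pi_5$ respectively, so $A\subset X$.

A set is *$i$-invariant* if membership in it does not depend on the $i$-th coordinate. A *line* is a set $u+\mathbb Ne_i$ with $u_i=0$. A down-set $D$ is *layered* if there is a chain of down-sets $\emptyset=D_0\subset\dots\subset D_r=D$ in which each difference $D_j\setminus D_{j-1}$ is invariant in some direction.

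**Lemma 3.1.** *$X$ and $A$ are layered.*

*Proof.* For $X$, add the boxes in the order $\Pi_1,\dots,\Pi_5,\Gamma_1,\dots,\Gamma_5$. The box $\Pi_1$ is $1$-invariant. Each column of the array defining the $\Pi_k$ is unimodal, so $\Pi_j\cap\Pi_k\subseteq\Pi_{k-1}$ for $j<k$. Hence the layer added by $\Pi_k$, for $k\ge2$, is $\Pi_k\setminus\Pi_{k-1}$. It is $k$-invariant because both boxes are.

Since $\Gamma_k\cap\{y_7=0\}\subseteq\Pi_k$, the layer added by $\Gamma_k$ is $(\Gamma_k\setminus\Gamma_{k-1})\cap\{y_7>0\}$, where $\Gamma_0=\emptyset$. It is also $k$-invariant.

For $A$, start with $A_1\cup A_2$, which is $7$-invariant. Adding $A_3$ gives the $1$-invariant layer $\{y\in A_3:y_3+y_5>0\}$. Adding $A_4$ then gives the $6$-invariant layer $\{y\in A_4:y_2+y_4>0\}$. ∎

We abbreviate $e_1+e_3+e_5$ to $e_{135}$, and so on. Consider the points
$$q_0=e_{135},\quad p_1=e_{1235},\quad q_1=e_{235},\quad p_2=e_{2345},\quad q_2=e_{245},\quad p_3=e_{2456},\quad q_3=e_{246},$$
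$$s_1=e_{35},\qquad s_2=e_{25},\qquad s_3=e_{24}.$$
The following properties can be read off from the definitions, for $j=1,2,3$.

* **(P1)** $p_j-e_{2j}=q_{j-1}$, $\;p_j-e_{2j-1}=q_j$, and $p_j-e_{2j-1}-e_{2j}=s_j$.
* **(P2)** $p_1,p_2,p_3,q_1,q_2\in Q$, and $q_0,q_3\in A$.
* **(P3)** Of the ten boxes defining $X$, only $\Pi_{2j-1}$ contains $p_j$.
* **(P4)** No $\Gamma_k$ contains $s_j$.

For $f:\mathbb N^7\to\mathbb R$ define
$$\partial_sf=\sum_{\sigma\subseteq\{1,\dots,7\}}(-1)^{|\sigma|}f(s+2e_\sigma),$$
$$\Psi(f)=\sum_{j=1}^3\partial_{s_j}f+f(q_1)+f(q_2)-f(p_1)-f(p_2)-f(p_3).$$
Since $3\cdot2^7+5=389$, we have
$$|\Psi(f)|\le389\max_{y\in\{0,1,2,3\}^7}|f(y)|.\tag{1}$$

**Lemma 3.2.** *We have $\Psi(\mathbf 1_Q)=-1$. If $T\subseteq Q$ is a line, or a cone of dimension at least $2$, then $\Psi(\mathbf 1_T)\ge0$.*

*Proof.* The functional $\partial_s$ vanishes on every function that is independent of some coordinate. By Lemma 3.1 it vanishes on $\mathbf 1_Q=\mathbf 1_X-\mathbf 1_A$. So (P2) gives $\Psi(\mathbf 1_Q)=2-3=-1$.

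Write $T=u+\mathbb N^Z=\prod_iT_i$. One of the ten boxes contains $u+re_Z$ for infinitely many $r$, and therefore contains $T$.

We claim that $\partial_s\mathbf 1_T\ge0$ for $s\in\{s_1,s_2,s_3\}$. For a line the value is $0$. For a cone with $|Z|\ge2$, writing $s(i)$ for the $i$-th coordinate of $s$, we have
$$\partial_s\mathbf 1_T=\prod_{i=1}^7\bigl(\mathbf 1_{T_i}(s(i))-\mathbf 1_{T_i}(s(i)+2)\bigr).$$
Suppose this is nonzero. Then $T$ contains a point $\ge s$, so by (P4) the box containing $T$ is some $\Pi_k$. Thus $Z=\{k,k+1\}$. For $i\notin Z$, the set $T_i$ is $\{0\}$ or $\{1\}$, so the nonzero factor is $1$. For $i\in Z$, the set $T_i$ is a ray, so the nonzero factor is $-1$. The product is $1$, which proves the claim.

If $T$ contains no $p_j$, we are done. Suppose $p_j\in T$. By (P3), $Z\subseteq\{2j-1,2j\}$. In particular $j$ is unique, so the negative terms of $\Psi(\mathbf 1_T)$ total $-1$.

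If $u\ne p_j$, which is always the case for a line, then $T$ contains $q_{j-1}$ or $q_j$ by (P1). This point is $q_1$ or $q_2$ by (P2), and it contributes $+1$. If $u=p_j$, then $Z=\{2j-1,2j\}$ and $\partial_{s_j}\mathbf 1_T=1$. In both cases $\Psi(\mathbf 1_T)\ge0$. ∎

## 4. Large depth with Stanley depth one

Fix $t\ge2$. For $L\in\mathbb N$ define the order-preserving map
$$\varphi:(\mathbb N^t)^7\to\mathbb N^7,\qquad \varphi(z_1,\dots,z_7)_i=\max(0,|z_i|-L).$$
Let $\widetilde X,\widetilde A,\widetilde Q$ be the preimages of $X,A,Q$. The first two are nonempty proper down-sets, and $\widetilde Q=\widetilde X\setminus\widetilde A$ is nonempty.

**Proposition 4.1.** *The sets $\widetilde X$ and $\widetilde A$ have depth and Stanley depth at least $t$, and $\operatorname{depth}\widetilde Q\ge t$. If $L$ is large enough, then $\operatorname{sdepth}\widetilde Q\le1$.*

*Proof.* The preimage of an invariant convex set is the product of $\mathbb N^t$ with a convex set. It therefore has depth and Stanley depth at least $t$. Lemma 3.1 and the depth lemma give the statements about $\widetilde X$ and $\widetilde A$. Since $K[\widetilde Q]$ is the kernel of the surjection $K[\widetilde X]\to K[\widetilde A]$, its depth is also at least $t$.

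For $y\in\mathbb N^7$ put
$$E_y=\{z:|z_i|=L+y_i\text{ for all }i\},\qquad\text{so that}\qquad |E_y|=\prod_{i=1}^7\binom{L+y_i+t-1}{t-1}.$$
Note that $\varphi(E_y)=\{y\}$. Let $R=20000$, and choose $L$ so large that
$$1\le|E_y|/|E_0|\le1+1/R\qquad\text{for all }y\in\{0,\dots,R\}^7.$$

Suppose that $\widetilde Q$ has a decomposition into cones $T$ of dimension at least $2$. Put $f_T(y)=|T\cap E_y|/|E_0|$. Then
$$\sum_Tf_T(y)=\frac{|E_y|}{|E_0|}\,\mathbf 1_Q(y).\tag{2}$$
By (1) and Lemma 3.2,
$$\sum_T\Psi(f_T)\le-1+389/R.\tag{3}$$

Let $c_k(r)$ be the number of monomials of degree $r$ in $k$ variables, with $c_k(r)=0$ for $r<0$. If $T$ has $k_i$ directions in block $i$ and its apex has degree $a_i$ in that block, then
$$|E_0|\,f_T(y)=\prod_{i=1}^7c_{k_i}(L+y_i-a_i).$$
There are two kinds of cones.

*First kind: all $k_i\le1$.* The product is either zero or the indicator function of a cone in $\mathbb N^7$ of the same dimension as $T$. That cone lies in $Q$ by (2). So $\Psi(f_T)\ge0$ by Lemma 3.2.

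*Second kind: some $k_i\ge2$.* Fix such an index $i=i(T)$. For $k\ge2$ the function $c_k$ is nondecreasing and convex on $\mathbb Z$, because $c_k(r)-c_k(r-1)=c_{k-1}(r)$ is nonnegative and nondecreasing. Put $f'_T(y)=f_T(y^{i\to0})$. This function is independent of $y_i$ and satisfies $0\le f'_T\le f_T$. It is therefore a nonnegative combination of indicator functions of disjoint lines contained in $Q$, so $\Psi(f'_T)\ge0$. For $y\in\{0,1,2,3\}^7$, convexity gives
$$0\le f_T(y)-f'_T(y)\le\frac3R\,f_T(y^{i\to R}).$$

Sum the last inequality over all cones of the second kind. By (2), each of the seven values of $i$ contributes at most $6/R$, so the sum is at most $42/R$. Using (1), we obtain
$$\sum_T\Psi(f_T)\ge-389\cdot42/R.$$
Together with (3), this gives $R\le389\cdot43=16727$, a contradiction. ∎

## 5. From modules to quotient rings and ideals

In this section $\emptyset\ne A\subsetneq X\subsetneq\mathbb N^n$ are arbitrary down-sets, $Q=X\setminus A$, and $g$ is a bound for both $A$ and $X$. A point of $(\mathbb N^n)^m$ consists of $m$ *blocks*. We write $(u;z)_k$ for the point whose $k$-th block is $u$ and whose other blocks form $z\in(\mathbb N^n)^{m-1}$.

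### 5.1. Quotient rings

Let $F\subseteq A$ be a nonempty finite down-set, and let $m,t\ge1$. For $C\subseteq\mathbb N^n$ put $C^{(k)}=F^{k-1}\times C\times F^{m-k}$. Define the down-set
$$D=\Bigl(\bigcup_{k=1}^mX^{(k)}\times\{0\}\Bigr)\cup\Bigl(\bigcup_{k=1}^mA^{(k)}\times\mathbb N^t\Bigr)\subseteq(\mathbb N^n)^m\times\mathbb N^t.\tag{4}$$
It is the disjoint union of the down-set $D_0=\bigl(\bigcup_kA^{(k)}\bigr)\times\mathbb N^t$ and the sets $D_k=Q^{(k)}\times\{0\}$ for $1\le k\le m$. The set $D_k$ consists of the points of $D$ whose $k$-th block is outside $A$, so it is closed upward in $D$. This gives an exact sequence
$$0\to\bigoplus_{k=1}^mK[D_k]\to K[D]\to K[D_0]\to0.\tag{5}$$

**Proposition 5.1.** *If $\operatorname{depth}Q\ge t\ge1$, there is a nonempty down-set $D$ with $\operatorname{depth}D\ge t$ and $\operatorname{sdepth}D\le\operatorname{sdepth}Q$.*

*Proof.* Use (4) with $F=A\cap[0,g]$ and $m=|F|+1$. The outer terms of (5) have depth at least $t$, so $\operatorname{depth}D\ge t$.

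Fix an optimal decomposition of $D$. For $1\le k\le m$ and $z\in F^{m-1}$, call the set $\{(y;z)_k:y\in Q\}\times\{0\}$ a *copy* of $Q$. The set $D_k$ is closed upward in $D$, and its coordinates outside block $k$ are bounded. So a cone meeting $D_k$ has all its directions in block $k$. It follows that each cone meets at most one copy.

At most $|F|^m$ cones have their apex in $F^m\times\{0\}$, and there are $m|F|^{m-1}>|F|^m$ copies. Choose a copy, indexed by $(k,z)$, that meets none of these cones.

For $y\in Q\cap[0,g]$, the cone containing $((y;z)_k,0)$ has apex $((u;z)_k,0)$ with $u\le y$ and $u\notin F$. Since $u\le g$, we have $u\notin A$. So the whole cone lies in the chosen copy. Lemma 2.1 gives $\operatorname{sdepth}Q\ge\operatorname{sdepth}D$. ∎

### 5.2. Ideals

**Proposition 5.2.** *If $\operatorname{depth}Q\ge t$, there is a nonempty proper up-set $U$, with complement $U^c$, such that*
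$$\operatorname{depth}U\ge t+1,\qquad\operatorname{sdepth}U\le\operatorname{sdepth}Q+1,\qquad\operatorname{sdepth}U^c\ge\min(\operatorname{sdepth}X,\operatorname{sdepth}A).$$

*Proof.* **Parameters.** Let $Y=\mathbb N^n\setminus X$ and $W=Q\cap[0,g]$. Both sets are nonempty. Put
$$j=4|W|,\qquad\xi=2^{-1/j},\qquad H=\sum_{y\in Y}\xi^{|y|}\in(0,\infty).$$
Choose an integer $m\ge\max\{2,\;t+1,\;2(|g|+1)\xi^{-|g|}H\}$. Let $a_r$ and $b_r$ be the numbers of points of total degree $r$ in $Y^{m-1}$ and $Y^m$ respectively. We claim that some $\ell\ge0$ satisfies
$$\frac{m|W|}{j+1}\,a_{\ell+j}+\sum_{i=0}^{|g|}b_{\ell+i}<m\,a_\ell.\tag{6}$$
Multiply each side by $\xi^\ell$ and sum over $\ell\ge0$. The right side gives $mH^{m-1}$. The left side gives at most
$$\frac{2m|W|}{4|W|+1}H^{m-1}+(|g|+1)\xi^{-|g|}H^m<mH^{m-1}.$$
This proves the claim. Fix such an $\ell$.

**Construction.** In $(\mathbb N^n)^m$ put
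$$U_k=\{(y;z)_k:y\in Q,\ z\in Y^{m-1},\ |z|\ge\ell\},\qquad U=Y^m\sqcup U_1\sqcup\dots\sqcup U_m.$$
Every point above a point of $U_k$ lies in $U_k\cup Y^m$. So $U$ is an up-set, and $K[U]/K[Y^m]=\bigoplus_kK[U_k]$. The set $Y^m$ has depth at least $m\ge t+1$. Each $U_k$ is the product of $Q$ with a nonempty up-set, so it has depth at least $t+1$. Hence $\operatorname{depth}U\ge t+1$.

**The complement.** Group the points of $U^c$ according to which of their blocks lie in $X$. At least one block does. If at least two do, the group is a product of copies of $X$ and $Y$. If exactly one does, the group is, up to the order of the blocks,
$$\bigl(X\times\{z\in Y^{m-1}:|z|<\ell\}\bigr)\ \sqcup\ \bigl(A\times\{z\in Y^{m-1}:|z|\ge\ell\}\bigr).$$
Every piece is a product of convex sets with $X$ or $A$ as a factor. This proves the bound on $\operatorname{sdepth}U^c$.

**The Stanley depth of $U$.** Fix an optimal decomposition of $U$. A *slice* is a pair $(k,z)$ with $1\le k\le m$, $z\in Y^{m-1}$ and $|z|=\ell$. There are $ma_\ell$ slices. A cone $T$ *belongs* to $(k,z)$ if its apex is $(u;z)_k$ with $u\in W$. Each cone belongs to at most one slice. If $T$ belongs to $(k,z)$, put
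$$T^\circ=\{y\in\mathbb N^n:(y;z)_k\in T\}.$$
This is the cone with apex $u$ whose directions are those of $T$ in block $k$.

For a fixed slice the cones $T^\circ$ are pairwise disjoint, and they cover $W$. To see the latter, let $y\in W$, and let $(u;z')_k$ be the apex of the cone containing $(y;z)_k$. Since $u\le y$, we have $u\notin Y$, so the apex lies in $U_k$. Thus $u\in W$ and $|z'|\ge\ell$. As $z'\le z$, this forces $z'=z$.

Call a cone $T$ belonging to $(k,z)$ *wide* if it has at least two directions outside block $k$. Call it *escaping* if $T^\circ\not\subseteq Q$. We count both kinds.

Fix $k$ and $u\in W$. A wide cone with apex $(u;z)_k$ contains at least $j+1$ of the $a_{\ell+j}$ points $(u;z')_k$ with $z'\in Y^{m-1}$ and $|z'|=\ell+j$. The cones are disjoint. Summing over $k$ and $u$, there are at most $m|W|a_{\ell+j}/(j+1)$ wide cones.

Suppose $T$ is escaping. Since $u\notin A$, the cone $T^\circ$ misses $A$, so it contains some $y\in Y$. Then $y\wedge g\in Y$, and $y\wedge g\in T^\circ$ because $u\le y\wedge g\le y$. So $T$ contains $(y\wedge g;z)_k$, a point of $Y^m$ of degree between $\ell$ and $\ell+|g|$. There are therefore at most $\sum_{i=0}^{|g|}b_{\ell+i}$ escaping cones.

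By (6), some slice has neither a wide nor an escaping cone. Its cones $T^\circ$ lie in $Q$, cover $W$, and have dimension at least $\operatorname{sdepth}U-1$. Lemma 2.1 gives $\operatorname{sdepth}Q\ge\operatorname{sdepth}U-1$. ∎

### 5.3. Proof of Theorem A

Take $t=\max(d,2)$ and the sets $\widetilde A\subset\widetilde X$ of Proposition 4.1, with $L$ large.

(a) Proposition 5.1 gives a down-set $D$ with $\operatorname{depth}D\ge d$ and $\operatorname{sdepth}D\le1$. By Lemma 2.3(a), $K[D^{[d]}]$ is Cohen–Macaulay of dimension $d$ and has Stanley depth at most $1$. Equality holds by Lemma 2.2.

(b) Proposition 5.2 gives an up-set $U$ with $\operatorname{depth}U\ge d+1$ and $\operatorname{sdepth}U\le2$. Its complement $D$ has $\operatorname{sdepth}D\ge d$, and $\operatorname{depth}D\ge d$ by the depth lemma. Define $I'$ by $S'/I'=K[D^{[d]}]$, with $h$ large. By Lemma 2.3, this ring is Cohen–Macaulay of dimension $d$, its Stanley depth is $d$, and $\operatorname{sdepth}I'\le2$. Since $\operatorname{depth}I'=d+1\ge2$, Lemma 2.2 gives $\operatorname{sdepth}I'=2$. ∎

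## 6. The squarefree case: proof of Theorem B

### 6.1. The lower bound

Fløystad and Herzog [FH, §3] proved that a nonzero squarefree monomial ideal in $n$ variables has Stanley depth at least $2s+1$, where $s$ is the largest integer with $(2s+1)(s+1)\le n+1$. Maximality of $s$ gives $2(s+2)^2>n$, so $2s+1>\sqrt{2n}-3$.

Let $B_1,\dots,B_r$ be the maximal supports of monomials in $I\setminus J$. The ideal $(x_i:i\notin B_j)$ is an associated prime of $I/J$, so $|B_j|\ge d$. Consider the monomials of $I\setminus J$ whose support lies in $B_j$ but in none of $B_1,\dots,B_{j-1}$. They span a nonzero squarefree ideal of $K[x_i:i\in B_j]$. As a vector space, $I/J$ is the direct sum of these $r$ ideals. Hence $\operatorname{sdepth}I/J\ge\sqrt{2d}-3$.

### 6.2. The construction

Return to the sets $A\subset X\subset\mathbb N^7$ of Section 3. Let $D\subset\mathbb N^{22}$ be given by (4), with $F=[q_0]\cup[q_3]$, three blocks, and one extra coordinate. Among the points of $D$ with last coordinate $0$, define two sets of $0/1$ vectors.

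* $\mathcal P$ consists of the points with one block in $\{p_1,p_2,p_3\}$ and the other two in $\{q_0,q_3\}$.
* $\mathcal R$ consists of the points with at most one block in $\{q_1,q_2\}$ and all other blocks in $\{q_0,q_3\}$.

Then $|\mathcal P|=36$ and $|\mathcal R|=24+8=32$. Moreover,
$$\text{if }p\in\mathcal P\text{ and }p^{i\to2}\in D,\text{ then }p-e_i\in\mathcal R.\tag{7}$$
Indeed, suppose the $k$-th block of $p$ is $p_j$. Then $p^{i\to2}\in D_k$, because $D_k$ is closed upward in $D$. Since $F\subseteq\{0,1\}^7$, the coordinate $i$ lies in block $k$. By (P3) it is coordinate $2j-1$ or $2j$ of that block, and (P1) gives (7).

Let $L\ge2$ and $t=L^2$. For $z\in(\mathbb N^t)^{22}$, let $n_i(z)$ be the number of nonzero entries of $z_i$. Define
$$\varphi_\pm(z)_i=\max\bigl(0,\pm(n_i(z)-L)\bigr),\qquad D_\pm=\varphi_\pm^{-1}(D).$$
The map $\varphi_+$ preserves order, the map $\varphi_-$ reverses it, and both depend only on the support of $z$. So $K[D_+]$ is a Stanley–Reisner ring and $K[D_-]$ is a squarefree ideal.

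**Lemma 6.1.** $\operatorname{depth}D_\pm\ge L^2-1$.

*Proof.* We use the same formulas to take preimages on any subset of the $22$ coordinates. Preimages of convex sets are convex. Preimages also respect products and the exact sequences of Section 2, except that $\varphi_-$ exchanges the submodule and the quotient.

The preimage of an invariant convex set has depth at least $t$. This applies to $D_0$. By Lemma 3.1, the preimages of $X$ and $A$ also have depth at least $t$. By the depth lemma, the preimage of $Q$ has depth at least $t-1$, and hence so do the preimages of $D_1,D_2,D_3$. Now apply the depth lemma to the analogue of (5). ∎

### 6.3. Long intervals have slowly varying density

The next lemma replaces the convexity used in Section 4.

**Lemma 6.2.** *For each $\varepsilon\in(0,1]$ there are $j,\kappa,L_0$ with the following property. Let $L\ge L_0$ and $|V|=L^2$. Let $[G,H]$ be an interval of subsets of $V$ with $|H\setminus G|\ge\kappa L$, and let $f(r)$ be the fraction of the $r$-subsets of $V$ that lie in $[G,H]$. Then, for $|r-L|\le2$,*
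$$|f(r)-f(r-1)|\le\varepsilon\bigl(f(r-1-j)+f(r-1)+f(r+j)\bigr).$$

*Proof.* Put $\delta=\varepsilon/8$, choose $j$ with $(1+\delta)^{-j}\le\varepsilon$, and put $\kappa=(j+4)/\delta$. Write $k=|H\setminus G|$ and $\lambda=k/L$, so that $j\le\delta\lambda$. We have $f(v)=\binom{k}{v-|G|}\big/\binom{L^2}{v}$.

Suppose $|v-L|\le j+3$ and $v>|G|$. Then
$$\frac{f(v)}{f(v-1)}=\theta_v\,\frac{\lambda}{v-|G|},\qquad\text{where}\quad\theta_v=\Bigl(1-\frac{v-|G|-1}{k}\Bigr)\frac{vL}{L^2-v+1}.$$
For $L\ge j+3$, the first factor of $\theta_v$ lies in $[1-2/\kappa,1]\subseteq[1-\delta/2,1]$. The second factor tends to $1$ as $L\to\infty$, uniformly in $v$. So we may choose $L_0$ such that $|\theta_v-1|\le\delta$ always holds.

Put $h=r-|G|$. If $h<0$, then $f(r)=f(r-1)=0$. Otherwise there are three cases.

*Case $0\le h\le(1-3\delta)\lambda$.* For $r\le v\le r+j$ we have $v-|G|\le(1-2\delta)\lambda$. Hence $f(v)\ge(1+\delta)f(v-1)$, which also holds trivially if $v=|G|$. So
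$$0\le f(r)-f(r-1)\le f(r)\le\varepsilon f(r+j).$$

*Case $h\ge(1+4\delta)\lambda$.* For $r-j\le v\le r$ we have $v-|G|\ge(1+3\delta)\lambda$. Hence $f(v)\le f(v-1)/(1+\delta)$. So
$$0\le f(r-1)-f(r)\le f(r-1)\le\varepsilon f(r-1-j).$$

*Remaining case.* The ratio $f(r)/f(r-1)$ lies between $\frac{1-\delta}{1+4\delta}$ and $\frac{1+\delta}{1-3\delta}$. It therefore differs from $1$ by at most $8\delta=\varepsilon$. ∎

### 6.4. The upper bound

Take $\varepsilon=1/2000$, with $\kappa$ and $L_0\ge2$ from Lemma 6.2, and let $L\ge L_0$. We claim that
$$\operatorname{sdepth}D_\pm<22(\kappa+2)L.\tag{8}$$

Fix a sign and suppose that (8) fails. Let $V_1,\dots,V_{22}$ be the sets of variables of the $22$ factors $\mathbb N^t$, and identify $0/1$ vectors with subsets of $\bigcup_iV_i$. Intersect an optimal decomposition of $D_\pm$ with the set of $0/1$ vectors. This partitions the subsets belonging to $D_\pm$ into intervals $E=[G,H]$ with $|H|\ge22(\kappa+2)L$.

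For $y\in\{0,1,2\}^{22}$, consider the subsets with exactly $L\pm y_i$ elements in $V_i$ for every $i$. Let $f_E(y)$ be the fraction of them that lie in $E$. Then
$$\sum_Ef_E(y)=\mathbf 1_D(y).$$
Discard the intervals with $f_E\equiv0$. Each remaining interval has $|G|\le22(L+2)\le44L$, so $H\setminus G$ has at least $\kappa L$ elements in some $V_i$. Choose one such $i$ for each interval, and let $\mathcal E_i$ be the set of intervals assigned to $i$.

Suppose that $y,y'\in\{0,1,2\}^{22}$ differ by $e_i$. Then
$$\sum_{E\in\mathcal E_i}|f_E(y)-f_E(y')|\le3\varepsilon.\tag{9}$$
To see this, note that $f_E(y)$ is a product of $22$ fractions, one for each of $V_1,\dots,V_{22}$. Apply Lemma 6.2 to the $i$-th fraction, multiply by the others, and sum over $E$. Each of the three resulting sums is at most $1$, because the intervals are disjoint.

Now let $p\in\mathcal P$ and fix $i$. If $p^{i\to2}\notin D$, then every $f_E$ vanishes at $p^{i\to2}$. At most two applications of (9) then give $\sum_{E\in\mathcal E_i}f_E(p)\le6\varepsilon$. Otherwise $p-e_i\in\mathcal R$ by (7), and
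$$\sum_{E\in\mathcal E_i}f_E(p)\le\sum_{E\in\mathcal E_i}f_E(p-e_i)+3\varepsilon.$$
For fixed $i$ the map $p\mapsto p-e_i$ is injective. Summing over $p$ and $i$ gives
$$36=\sum_{p\in\mathcal P}\sum_Ef_E(p)\le\sum_{q\in\mathcal R}\sum_Ef_E(q)+22\cdot36\cdot6\varepsilon=32+\frac{4752}{2000}<35.$$
This contradiction proves (8).

Given $d$, take the least $L\ge L_0$ with $L^2-1\ge d$. Then $L=O(\sqrt d)$. Lemma 6.1 and (8), applied to $D_-$, give part (b) of Theorem B. For part (a), apply Lemma 2.3(a) to $D_+$ with $h=1$. The resulting ring is again a Stanley–Reisner ring. ∎

## 7. Betti posets, and dimension two

**Proof of Corollary C.** Let $I\subset S$ be a monomial ideal and let $p$ be the projective dimension of $S/I$. Katthän [Ka2, Theorem 3.3, Proposition 3.4 and the proof of Theorem 3.1] constructs ideals $I_1\subset S_1$ and $I_2\subset S_2$ with isomorphic Betti posets such that
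$$\operatorname{spdim}S_1/I_1\ge\operatorname{spdim}S/I,\qquad\operatorname{spdim}I_1\ge\operatorname{spdim}I,$$
$$\operatorname{spdim}S_2/I_2\le p+1,\qquad\operatorname{spdim}I_2\le p.$$
By the Auslander–Buchsbaum formula, the quotient in Theorem A(a) has $\operatorname{spdim}=p+d-1$, and the ideal in Theorem A(b) has $\operatorname{spdim}=p+d-2$. In both cases the difference is at least $d-2$. ∎

In Katthän's construction, the lcm-lattice of $I_2$ is the augmented face lattice of an acyclic simplicial complex. The lcm-lattice of $I_1$ lies above it and has the same total Betti numbers. This is the setting of [Ma, §6], where the minimal resolution is shown to lift to the larger lattice. Corollary C shows that Stanley projective dimension can nevertheless jump by any amount.

**The assertion in [Po].** In $S=K[x_1,x_2,x_3,x_4]$ let
$$J=(x_3^2,x_4)\cap(x_1,x_4)\cap(x_1,x_2^2)\ \subset\ I=(x_2,x_3^2,x_4)\cap(x_1,x_2^2,x_3).$$
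The polarization of $I/J$ is the module of the relative complex in [DGKM, Remark 3.6].

The ideal $J=(x_1x_4,\,x_2^2x_4,\,x_1x_3^2)$ is generated by the maximal minors of
$$\begin{pmatrix}x_2^2&x_1&0\\x_3^2&0&x_4\end{pmatrix}.$$
So $S/J$ is Cohen–Macaulay of dimension $2$, and its multiplicity is $2+1+2=5$. The ring $S/I$ has depth and dimension $1$. Hence $I/J$ is Cohen–Macaulay of dimension $2$ and multiplicity $5$.

A decomposition of Stanley depth $2$ would have exactly five summands. Their apexes would have to be the five minimal generators
$$x_1x_2,\quad x_2^2,\quad x_2x_3,\quad x_3^2,\quad x_3x_4.$$
The summand containing $x_1x_2x_3$ must have variables $x_1,x_2$, so it is $x_2x_3K[x_1,x_2]$. Likewise, the summand containing $x_2x_3x_4$ is $x_2x_3K[x_3,x_4]$. These two summands overlap, so $\operatorname{sdepth}I/J=1$.

The proof in [Po] uses its Theorem 2.8, which would make $(I+\mathfrak p)/\mathfrak p$ a principal ideal of $S/\mathfrak p$ for some associated prime $\mathfrak p$ of $J$. Here the three ideals are $(x_1x_2,x_2^2)$, $(x_2,x_3)^2$ and $(x_3^2,x_3x_4)$, and none is principal.

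**A remaining question.** Our examples have large projective dimension. We do not know whether $\operatorname{spdim}S/I$ is bounded by a function of the projective dimension of $S/I$.

## References

[Ci] M. Cimpoeaş, *Some remarks on the Stanley depth for multigraded modules*, Le Matematiche 63 (2008), 165–171.

[DGKM] A. M. Duval, B. Goeckner, C. J. Klivans, J. L. Martin, *A non-partitionable Cohen–Macaulay simplicial complex*, Adv. Math. 299 (2016), 381–395; arXiv:1504.04279.

[FH] G. Fløystad, J. Herzog, *Gröbner bases of syzygies and Stanley depth*, J. Algebra 328 (2011), 178–189; arXiv:1003.4495.

[GPW] V. Gasharov, I. Peeva, V. Welker, *The lcm-lattice in monomial resolutions*, Math. Res. Lett. 6 (1999), 521–532.

[He] J. Herzog, *A survey on Stanley depth*, in: Monomial Ideals, Computations and Applications, Lecture Notes in Math. 2083, Springer, 2013, 3–45.

[HSZ] J. Herzog, A. Soleyman Jahan, X. Zheng, *Skeletons of monomial ideals*, Math. Nachr. 283 (2010), 1403–1408.

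[HVZ] J. Herzog, M. Vladoiu, X. Zheng, *How to compute the Stanley depth of a monomial ideal*, J. Algebra 322 (2009), 3151–3169.

[IKM] B. Ichim, L. Katthän, J. J. Moyano-Fernández, *Stanley depth and the lcm-lattice*, J. Combin. Theory Ser. A 150 (2017), 295–322; arXiv:1405.3602.

[Ka1] L. Katthän, *Stanley depth and simplicial spanning trees*, J. Algebraic Combin. 42 (2015), 507–536.

[Ka2] L. Katthän, *Betti posets and the Stanley depth*, Arnold Math. J. 2 (2016), 267–276; arXiv:1509.08275.

[KY] M. T. Keller, S. J. Young, *Combinatorial reductions for the Stanley depth of $I$ and $S/I$*, Electron. J. Combin. 24 (2017), Paper 3.48.

[Ma] S. Mapes, *Finite atomic lattices and resolutions of monomial ideals*, J. Algebra 379 (2013), 259–276; arXiv:1009.1430.

[Po] D. Popescu, *Stanley depth of multigraded modules*, J. Algebra 321 (2009), 2782–2797. Statement numbers refer to arXiv:0801.2632.

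[St] R. P. Stanley, *Linear Diophantine equations and local cohomology*, Invent. Math. 68 (1982), 175–193.
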